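\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\se}{\mathsf{e}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\bf\Large Homogenized dielectrics\\[5pt] with compactly supported bound states}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{2ex}
\centerline{\parbox{0.9\textwidth}{
{\bf Abstract.}\
We construct bounded, lossless, isotropic dielectric bodies that trap light for all time.
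For any two distinct positive permittivities, however close, and any frequency, there is a bounded measurable arrangement of one material in the other for which the nonmagnetic Maxwell system has a compactly supported eigenfield.
Its eigenvalue is embedded in the continuous spectrum.
The same happens for a H\"older continuous scalar permittivity arbitrarily close to a constant.
The state is first designed in a weakly anisotropic effective medium, as a sum of evanescent wave packets.
Repeated lamination then transfers it to an isotropic microstructure at exactly the same frequency.
It follows that unique continuation fails for isotropic Maxwell systems, that two-phase photonic crystals can have flat bands at any contrast, and that size and contrast place no bound on how long a resonator made of finitely many cubes can hold a wave.
}}

\vspace{3ex}
\hrule

\section{Introduction}

An electromagnetic bound state in the continuum (BIC) is a time-harmonic field of finite energy at a frequency at which the surrounding medium carries radiation. This paper concerns the simplest setting for such a state: a bounded body in free space, nonmagnetic, with a real scalar permittivity lying between two positive constants. The question is whether a body of this kind can hold a field without radiating. It is equivalent to the uniqueness question for time-harmonic scattering by the body. The expected answer has been no. We show that the answer is yes, even when the body is made of a single material whose permittivity is arbitrarily close to that of its surroundings.

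\begin{theorem*}[Informal statement of Theorems~\ref{thm:two} and~\ref{thm:holder} in \S\ref{sec:what}]
For every frequency and every contrast there is a bounded body of isotropic dielectric in vacuum that supports a nonzero, compactly supported solution of Maxwell's equations at that frequency. The body may consist of one homogeneous material filling a measurable set. It may instead have a H\"older continuous scalar permittivity.
\end{theorem*}

The reason for expecting the opposite is a two-step argument, given as a non-existence principle in the review \cite{Hsu}. By Rellich's lemma, a bound state vanishes outside a ball containing the body. One then continues this zero field inward. The known compact BICs avoid the second step by using a singular material, such as the shell of zero permittivity in \cite{Silveirinha,MonticoneAlu}. The other familiar BICs live in unbounded structures; see \cite{Hsu}, and \cite{Shi} for recent work on confinement in three-dimensional crystals without a band gap.

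The second step is a unique continuation theorem. It is known for Lipschitz coefficients \cite{NguyenWang}, and uniqueness for the scattering problem extends to piecewise Lipschitz coefficients \cite{Ball}. For coefficients that are only bounded, uniqueness is known under a radial monotonicity condition \cite{CMS}. For the scalar Helmholtz equation $\Delta u+\omega^2\eps u=0$, unique continuation holds for every bounded $\eps$.

The counterexamples in the literature rely on anisotropy. Pli\'s \cite{Plis} and Miller \cite{Miller} showed that unique continuation fails for elliptic equations with H\"older matrix coefficients, and Filonov \cite{Filonov} obtained a compactly supported eigenfunction. The result closest to ours is due to Demchenko \cite{Demchenko}, who constructed a compactly supported solution of Maxwell's equations with matrix-valued H\"older permittivity and permeability. These examples do not decide the case of a scalar permittivity and unit permeability, which is the standard model of dielectric optics. The relevance of homogenization and unique continuation to the design of resonators with small losses is discussed in \cite{EllerKarabash}.

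Our strategy resembles that of Cherednichenko and Shipman \cite{CS}. Working with periodic metric graphs, they fix the frequency, construct a BIC in a homogenized medium that has more structure than its constituents, and return to the microstructure with a scale-dependent adjustment that keeps the frequency exact. They also stress that convergence of operators alone does not preserve an embedded eigenvalue. Our argument has a similar outline. In their work the extra structure is a pair of dispersive channels, and a symmetry protects the state during the return. Here the extra structure is the weak anisotropy created by lamination. No channel of free space has a spectral gap, so we protect the state differently: every adjustment is made through a compactly supported vector potential and therefore radiates nothing.

The first ingredient is a bound state for a permittivity tensor that is close to the identity, with unit permeability. We prescribe the envelope of the field and fill it with evanescent wave packets. In three dimensions there is a whole circle of admissible wave vectors at each point, so neighbouring packets can be prevented from cancelling. Switching between complex exponentials is the classical source of non-uniqueness \cite{Plis,Hormander}. A short fixed-point argument then removes the error near the zeros of the field, where no choice of permittivity could absorb it.

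The second ingredient is the transfer to isotropic media. Anisotropic media can be approximated by isotropic ones in the sense of homogenization \cite{MarinoSpagnolo}, but we need an exact solution. For two materials we use convex integration \cite{MullerSverak,DeLellisSzekelyhidi}, which was applied to planar isotropic conductivities in \cite{AFS}. For H\"older permittivities we use Nash's iteration \cite{Nash}, with mollification as in \cite{CDS}. Each of its steps is a small-amplitude homogenization \cite{Tartar}.

We know of no earlier BIC in a bounded isotropic medium with permittivity bounded above and away from zero. The two-phase body is necessarily irregular, by \cite{Ball}, and we do not determine the optimal H\"older exponent.

Section~\ref{sec:media} introduces the operator and the potential. Section~\ref{sec:results} gives the heuristics and states the results. Section~\ref{sec:effective} constructs the effective state, and Sections~\ref{sec:two} and~\ref{sec:holder} transfer it to isotropic media. Section~\ref{sec:cons} treats crystals and finite structures. The wave-packet computation is in the Appendix. In outline, the argument runs as follows.

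\begin{itemize}
\item A potential $\Pi$ generates fields $E$ and $D$ with $\curl\curl E=D$. We need a compactly supported $\Pi$ for which $D=\eps E$ with scalar $\eps$.
\item In a ball of large radius $R$, a sum of wave packets makes $D-E$ small compared with the envelope of $E$.
\item After a correction near the zeros of $E$, one has $|D-E|\le CR^{-1/2}|E|$ at every point.
\item Every such pair $(E,D)$ is the average field of a laminate of two isotropic materials.
\item Inserting finer and finer laminates into $\Pi$ gives $D=\eps E$ in the limit, with the same frequency and support in the same ball.
\end{itemize}

\section{Dielectric media and bound states}\label{sec:media}

\subsection{The Maxwell operator}

Let $\eps$ be a measurable scalar function on $\RR^3$, bounded above and below by positive constants. The Maxwell operator $\eps^{-1}\curl\curl$ is the self-adjoint operator in $L^2(\RR^3,\eps\,dx)^3$ associated with the form $\int|\curl E|^2$. A \emph{bound state} at frequency $\omega>0$ is a nonzero field $E\in L^2$ satisfying
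\begin{equation}\label{maxwell}
\curl\curl E=\omega^2\eps E
\end{equation}
in the sense of distributions. Such a field has $\dv(\eps E)=0$, and $\curl E\in L^2$ by Plancherel's theorem. It is therefore an eigenfunction of the Maxwell operator.

If $\eps$ is constant outside a ball, truncated plane waves supported far away show that the essential spectrum is $[0,\infty)$. Every bound state is then spectrally embedded. All fields below are real.

\subsection{Reduction to a vector potential}

For a smooth vector field $\Pi$, a Hertz potential, put
\begin{equation}
\cE\Pi=\nabla\dv\Pi+\Pi,\qquad \cD\Pi=\curl\curl\Pi .
\end{equation}
Then
\begin{equation}\label{hertz}
\curl\cE\Pi=\curl\Pi,\qquad \curl\curl\cE\Pi=\cD\Pi,\qquad \cD\Pi-\cE\Pi=-(\Delta+1)\Pi .
\end{equation}
Thus $E=\cE\Pi$ solves (\ref{maxwell}) with $\omega=1$ if $\cD\Pi=\eps\,\cE\Pi$.

If matrices are allowed, a permittivity can be read off from the fields. For vectors $E\neq0$ and $F$, the symmetric matrix
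\begin{equation}\label{Sdef}
S(E,F)=\frac{F\otimes E+E\otimes F}{|E|^2}-\frac{(F\cdot E)\,E\otimes E}{|E|^4}
\end{equation}
satisfies $S(E,F)E=F$ and $|S(E,F)|\le3|F|/|E|$. With $F=\cD\Pi-\cE\Pi$, the field $E=\cE\Pi$ solves Maxwell's equations for the tensor $I+S(E,F)$.

\section{Homogenization results}\label{sec:results}

\subsection{Heuristics of the effective medium}

This subsection is motivation and is not used in the proofs. A fine laminate of the permittivities $1\pm\kappa$ in equal proportions has effective permittivity $1$ along the layers and $1-\kappa^2$ across them. Mixtures of the two materials can therefore imitate anisotropy of size $\kappa^2$.

A wave $e^{(i\xi-\eta)\cdot x}$ solves the Helmholtz equation $(\Delta+1)u=0$ when $\xi\perp\eta$ and $|\xi|^2=1+|\eta|^2$. Any decay vector $\eta$ is allowed. An envelope that varies on the scale $R$ can thus be followed by packets of width $R^{1/2}$, with relative error $R^{-1/2}$. Anisotropy of the same size absorbs this error. One expects trapping once $R^{-1/2}$ is smaller than $\kappa^2$.

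\subsection{What is proved}\label{sec:what}

Write $B_R$ for the open ball of radius $R$ about the origin.

\begin{theorem}[Two isotropic materials]\label{thm:two}
There is an absolute constant $C$ with the following property. Let $0<\eps_1<\eps_2$, and put
\[
\bar\eps=\frac{\eps_1+\eps_2}{2},\qquad \kappa=\frac{\eps_2-\eps_1}{\eps_2+\eps_1}.
\]
Suppose that $\omega,R>0$ satisfy $\omega\sqrt{\bar\eps}\,R\ge C\kappa^{-4}$. Then there is a measurable set $\Omega\subset B_R$ such that the medium with $\eps=\eps_2$ in $\Omega$ and $\eps=\eps_1$ elsewhere has a bound state at frequency $\omega$ supported in $\overline{B_R}$.
\end{theorem}

\begin{theorem}[Graded isotropic media]\label{thm:holder}
For every $\kappa\in(0,1)$ there are $R>0$ and a scalar function $\eps$, equal to $1$ outside $B_R$ and satisfying $\|\eps-1\|_{C^{1/25}(\RR^3)}\le\kappa$, that has a bound state $E\in C^{1/25}(\RR^3)$ at frequency $1$ supported in $\overline{B_R}$.
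\end{theorem}

Since $E$ vanishes outside the ball, $\eps$ can be changed freely there. In Theorem~\ref{thm:holder} one may multiply $\eps$ by $(1-\kappa)^{-1}$, taper it to $1$ outside the ball, and rescale $x$. This gives a graded body in vacuum with $\eps\ge1$ and a bound state at any prescribed frequency.

Absolute continuity for periodic Maxwell operators is known for smooth scalar coefficients \cite{Morame}; see \cite{Kuchment} for a discussion of the problem for photonic crystals. It does not extend to all two-phase crystals.

\begin{corollary}[Flat bands]\label{cor:flat}
For any $0<\eps_1<\eps_2$ and $\omega>0$, there is a periodic medium taking only the values $\eps_1$ and $\eps_2$ for which $\omega^2$ is an eigenvalue of infinite multiplicity. There is also a periodic H\"older continuous scalar medium with this property.
\end{corollary}

The last result concerns bodies with finitely many flat faces.

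\begin{corollary}[No bound on lifetimes]\label{cor:life}
Let $\eps_1,\eps_2,\omega,R$ be as in Theorem~\ref{thm:two}. There is a nonzero divergence-free field $H_0\in L^2$, supported in $\overline{B_R}$, with the following property. For all $T,\gamma>0$ there is a finite union of cubes in $B_R$ such that, with $\eps=\eps_2$ on the cubes and $\eps=\eps_1$ elsewhere, the solution of Maxwell's equations with initial electric field $0$ and initial magnetic field $H_0$ has at most the fraction $\gamma$ of its energy outside $B_R$ at each time $t\in[0,T]$.
\end{corollary}

\section{A bound state in the effective medium}\label{sec:effective}

\subsection{Scales}

Throughout this section $R$ is large, and constants do not depend on $R$. On $B=B_R$ define
\begin{equation}
s=1-\frac{|x|^2}{R^2},\quad k=s^{-2},\quad h=\Big(\frac sR\Big)^{1/2},\quad \ell=\frac1{hk},\quad W=e^{-R/s},\quad w=k^2W .
\end{equation}
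Here $W$ is the envelope of the potential and $w$ that of the field, $k\ge1$ is the local wave number, $\ell$ is the width of a packet, and $h\le R^{-1/2}$ is the relative error. The decay vector is
\[
\eta=-\nabla\log W=2kx/R .
\]
We have $1+|\eta|^2=k^2(s^4-4s+4)$ and $h^2k=1/(Rs)$. Hence, for real $p$ and $m\ge0$,
\begin{equation}\label{scales}
k\le\sqrt{1+|\eta|^2}\le2k,\qquad |\nabla^ms^p|\le C_{m,p}\,s^p(h^2k)^m,\qquad |\nabla^m\eta|\le C_m\,k\,(h^2k)^m .
\end{equation}
Since $\ell=hRs$ and $|\nabla s|\le2/R$, the following hold for every $x\in B$.
\begin{itemize}
\item[(S1)] The ball $B(x,10\ell(x))$ lies in $B$. On it, $s,k,h,\ell$ vary by a factor $1+O(h)$, and $\eta$ varies by $O(hk)$.
\item[(S2)] On the ball $B(x,2/k(x))$, the functions $W$ and $w$ vary by a bounded factor.
\end{itemize}

For a positive weight $v$, write $f\in\cO(v)$ if $f$ is smooth in $B$ and $|\nabla^mf|\le C_mk^mv$ for every $m\ge0$. By (\ref{scales}), $W^{\pm1}\in\cO(W^{\pm1})$ and $w^{\pm1}\in\cO(w^{\pm1})$. A function in $\cO(W)$ extends by zero to a smooth function on $\RR^3$.

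\begin{proposition}\label{prop:eff}
There are $R_0,\tau>0$ such that for every $R\ge R_0$ there is a vector field $\Pi_0\in\cO(W)$ for which $E_0=\cE\Pi_0$ and $F_0=\cD\Pi_0-\cE\Pi_0$ satisfy
\begin{itemize}
\item[\rm(i)] $E_0\in\cO(w)$ and $F_0\in\cO(hw)$;
\item[\rm(ii)] $F_0=0$ at every point where $|E_0|<\tau w$;
\item[\rm(iii)] $|E_0|\ge\tau w$ at some point of $B$.
\end{itemize}
In particular,
\begin{equation}\label{pointwise}
|F_0|\le CR^{-1/2}|E_0|\quad\text{on }\RR^3 .
\end{equation}
\end{proposition}

By (\ref{Sdef}), $E_0$ is a bound state for a symmetric permittivity tensor within $CR^{-1/2}$ of the identity. The proof occupies the next two subsections. Fix $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$.

\subsection{Wave packets}

Choose a maximal family of points $x_j\in B$ with
\[
|x_i-x_j|\ge\min\{\ell(x_i),\ell(x_j)\}\qquad(i\ne j).
\]
Write $\ell_j,k_j,\eta_j$ for the values of $\ell,k,\eta$ at $x_j$. By maximality, the balls $B(x_j,\ell_j)$ cover $B$. Call $i$ and $j$ neighbours if $B(x_i,2\ell_i)$ meets $B(x_j,2\ell_j)$. By (S1), neighbours have comparable radii. A volume count then shows that each index has at most $N$ neighbours, itself included, where $N$ is an absolute constant.

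Choose unit vectors $p_j$ with $\eta_j=|\eta_j|p_j$. Next choose unit vectors $n_j\perp p_j$, one after another, so that
\begin{equation}\label{sep}
|n_i\pm n_j|\ge\sigma:=\frac1{10N}\qquad\text{for distinct neighbours }i,j .
\end{equation}
This is possible because each earlier neighbour excludes at most two arcs of length $2\pi\sigma$ from the unit circle orthogonal to $p_j$. Put
\begin{equation}
\xi_j=\sqrt{1+|\eta_j|^2}\;n_j,\qquad \chi_j(x)=\chi\Big(\frac{x-x_j}{\ell_j}\Big),\qquad \Pi_*=W\sum_j\chi_j\,p_j\cos(\xi_j\cdot x).
\end{equation}
Then $\Pi_*\in\cO(W)$ and $E_*:=\cE\Pi_*\in\cO(w)$. The computation in the Appendix gives
\begin{equation}\label{packets}
f_*:=(\Delta+1)\Pi_*\in\cO(hw),\qquad \frac{E_*}{w}=\sum_j\chi_j\re\big(v_je^{i\xi_j\cdot x}\big)+O(h),
\end{equation}
with constant vectors $v_j\in\mathbb C^3$ satisfying $1\le|v_j|\le8$.

The error $f_*$ is small compared with $w$, but $E_*$ may have zeros. The next lemma shows that the set where $E_*$ is small is thin on the scale of a wavelength.

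\begin{lemma}\label{lem:thin}
There is a function $\mathfrak m(t)$, independent of $R$ and tending to $0$ as $t\to0$, with the following property. For each $t>0$, all sufficiently large $R$, and all $x\in B$,
\[
k(x)^3\,\big|\{x'\in B(x,2/k(x)) : |E_*(x')|\le t\,w(x')\}\big|\le\mathfrak m(t).
\]
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the family of functions
\[
T(y)=\sum_{j=1}^{N'}\re\big(c_je^{i\zeta_j\cdot y}\big),\qquad |y|\le2,
\]
where $1\le N'\le N$, the $c_j\in\mathbb C^3$ satisfy $1\le\max_j|c_j|\le8$, and the $\zeta_j\in\RR^3$ satisfy $\frac12\le|\zeta_j|\le3$ and $|\zeta_i\pm\zeta_j|\ge\sigma/2$ for $i\ne j$. This family is compact in the uniform norm. The frequencies $\pm\zeta_j$ are distinct, so each $T\in\mathcal T$ is a nonzero real-analytic function. Its zero set therefore has measure zero.

Put
\[
\mathfrak m(t)=\sup_{T\in\mathcal T}\big|\{|y|\le2:|T(y)|\le2t\}\big| .
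\]
Suppose that $T_n\to T$ in $\mathcal T$ and $t_n\to0$. For each $t>0$, the sets $\{|T_n|\le2t_n\}$ eventually lie in $\{|T|\le t\}$, so their measures tend to zero. By compactness, $\mathfrak m(t)\to0$ as $t\to0$.

Now fix $x\in B$. The ball $B(x,2/k(x))$ lies in one of the balls $B(x_j,2\ell_j)$, so it meets at most $N$ of them. On it, each $\chi_j$ differs from $\chi_j(x)$ by $O(h)$. By (\ref{packets}),
\[
\frac{E_*}{w}\Big(x+\frac y{k(x)}\Big)=T(y)+O(h),\qquad |y|\le2,
\]
where $c_j=\chi_j(x)v_je^{i\xi_j\cdot x}$ and $\zeta_j=\xi_j/k(x)$, and $j$ runs over the indices with $\chi_j(x)\ne0$. These indices are pairwise neighbours, and $\chi_j(x)=1$ for at least one of them. So $T\in\mathcal T$ by (\ref{scales}), (S1) and (\ref{sep}). For large $R$ the term $O(h)$ is at most $t$, and the lemma follows.
\end{proof}

\subsection{Removing the error near the zeros of the field}

\begin{proof}[Proof of Proposition~\ref{prop:eff}]
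Let $\Gamma(x)=-\cos|x|/(4\pi|x|)$, a fundamental solution of $\Delta+1$. Truncate it at the local wavelength:
\[
(Pg)(x)=\int_B\Gamma(x-x')\,\chi\big(2k(x')(x-x')\big)\,g(x')\,dx' .
\]
Then $(\Delta+1)Pg=g+Qg$. The kernel of $Q$ consists of the terms in which a derivative falls on $\chi$. It is supported where $\frac12\le k(x')|x-x'|\le1$, and so
\begin{equation}\label{Qkernel}
|\nabla_x^mQ(x,x')|\le C_mk(x)^{3+m},\qquad Q(x,x')=0\ \text{ for }|x-x'|\ge2/k(x).
\end{equation}
We also have
\begin{equation}\label{Pbound}
g\in\cO(hw)\ \Longrightarrow\ Pg\in\cO(hW).
\end{equation}
To see this, write $Pg(x)=\int\Gamma(z)\chi(2k(x-z)z)g(x-z)\,dz$ and differentiate under the integral. By (\ref{scales}), (S1) and (S2), each derivative costs at most a factor $Ck$. Moreover, $\int_{|z|\le2/k}|\Gamma|\le Ck^{-2}$.

Let $\tau>0$, and put
\[
Z=\{|E_*|\le4\tau w\},\qquad \theta=\chi\Big(\frac{E_*}{2\tau w}\Big).
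\]
Then $\theta$ vanishes outside $Z$ and equals $1$ where $|E_*|\le2\tau w$. Consider the Banach space of measurable fields $g$ that vanish outside $Z$, with norm $\|g\|=\sup|g|/(hw)$. For large $R$, Lemma~\ref{lem:thin}, (\ref{Qkernel}), (S1) and (S2) give
\begin{equation}\label{Qbound}
|\nabla^mQg|\le C'_m\,\mathfrak m(4\tau)\,\|g\|\,k^mhw ,
\end{equation}
where $C_m'$ does not depend on $\tau$. Fix $\tau$ so that $C_0'\mathfrak m(4\tau)\le\frac12$ and $\mathfrak m(4\tau)<1$. From now on constants may depend on this $\tau$. In particular, $\theta\in\cO(1)$.

By the contraction principle, the equation
\[
g=-\theta\,(f_*+Qg)
\]
has a solution with $\|g\|\le C$. By (\ref{Qbound}), $Qg\in\cO(hw)$. The equation then shows that $g\in\cO(hw)$.

Set $\Pi_0=\Pi_*+Pg$. By (\ref{Pbound}) and (\ref{hertz}),
\[
E_0-E_*\in\cO(hw),\qquad F_0=-(f_*+g+Qg)=-(1-\theta)(f_*+Qg)\in\cO(hw).
\]
This proves (i). For large $R$ we have $|E_0-E_*|\le\tau w$. So $\theta=1$ wherever $|E_0|<\tau w$, which proves (ii). Since $\mathfrak m(4\tau)<1$, the set $Z$ is not all of $B$, which proves (iii). Finally, (\ref{pointwise}) follows from (i), (ii) and $h\le R^{-1/2}$.
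\end{proof}

\section{Transfer to two isotropic materials}\label{sec:two}

We prove Theorem~\ref{thm:two}. After rescaling $x$ by $\omega\sqrt{\bar\eps}$, we may assume that $\omega=1$, that the permittivities are $a=1-\kappa$ and $b=1+\kappa$, and that $R\ge C\kappa^{-4}$. Taking $C$ large, Proposition~\ref{prop:eff} applies and gives
\begin{equation}\label{small}
|F_0|\le\tfrac12\kappa^2|E_0| .
\end{equation}

\subsection{The fields of a laminate}

Describe a pair of vectors $(E,D)$ by $z=(X,Y)\in\RR^6$, where
\begin{equation}
E=X+Y,\qquad D=aX+bY .
\end{equation}
Then $D=aE$ exactly when $Y=0$, and $D=bE$ exactly when $X=0$. The goal is therefore to make
\[
d(z)=\min\{|X|,|Y|\}
\]
vanish. We work in the open set
\[
U=\big\{(X,Y): X\cdot Y>\sqrt{ab}\,|X||Y|\big\}.
\]
For a potential $\Pi$, let $z[\Pi]$ be the function corresponding to $(\cE\Pi,\cD\Pi)$. Call $\Pi$ \emph{admissible} if it is smooth, supported in $\overline B$, and $z[\Pi](x)\in U\cup\{0\}$ for every $x$.

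The potential $\Pi_0$ is admissible. Where $E_0=0$ we have $z=0$ by (\ref{small}). Elsewhere,
\[
2\kappa X=\kappa E_0-F_0,\qquad 2\kappa Y=\kappa E_0+F_0 .
\]
With $t=|F_0|/(\kappa|E_0|)\le\kappa/2$, this gives
\[
\frac{X\cdot Y}{|X||Y|}\ge\frac{1-t^2}{1+t^2}\ge1-\frac{\kappa^2}2>\sqrt{1-\kappa^2}=\sqrt{ab}.
\]

For an admissible $\Pi$ we have $E\cdot D=a|X|^2+b|Y|^2+2X\cdot Y\ge a|z|^2$. Integration by parts gives
\begin{equation}\label{energy}
a\,\|z[\Pi]\|_{L^2}^2\le\int\cE\Pi\cdot\cD\Pi=\int|\curl\Pi|^2 .
\end{equation}

Across a plane interface, the jumps of $E$ and $D$ are orthogonal. The next lemma provides jumps of this kind that stay in $U$.

\begin{lemma}\label{lem:segment}
For every $z\in U$ there is $\bar z\in\RR^6$, corresponding to a pair $(\bar E,\bar D)$, such that
\[
\bar E\cdot\bar D=0,\qquad |\bar z|\ge\frac a{2b}\,d(z),\qquad z+t\bar z\in U\quad\text{for }|t|\le1 .
\]
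\end{lemma}

\begin{proof}
Let $\hat X,\hat Y$ be the unit vectors along $X,Y$, and let $c=\hat X\cdot\hat Y\in(\sqrt{ab},1]$. The equation $a\varrho^2-2c\varrho+b=0$ has a positive root $\varrho$. Since $a+b=2$ and $c\le1$, this root satisfies $(\varrho-1)(a\varrho-b)\le0$. So $1\le\varrho\le b/a$. Put
\[
\bar z=\frac a{2b}\,d(z)\,(-\varrho\hat X,\ \hat Y).
\]
Then $\bar E\cdot\bar D$ is a multiple of $a\varrho^2-2c\varrho+b=0$. For $|t|\le1$, the two components of $z+t\bar z$ are positive multiples of $X$ and $Y$. The angle between them is unchanged, so $z+t\bar z\in U$.
\end{proof}

\begin{lemma}\label{lem:step}
There is $c_0>0$, depending only on $\kappa$, such that for every admissible $\Pi$ there are admissible potentials $\Pi^n$ with $\Pi^n\to\Pi$ in $C^1$, $z[\Pi^n]\rightharpoonup z[\Pi]$ weakly in $L^2$, and
\[
\|z[\Pi^n]-z[\Pi]\|_{L^2}^2\ge c_0\int d(z[\Pi])^2 .
\]
\end{lemma}

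\begin{proof}
Write $z=z[\Pi]$. The set $\{x:z(x)\in U\}$ is an open subset of $B$, and $d(z)=0$ outside it. For a point $x_0$ of this set, let $\bar z$ be given by Lemma~\ref{lem:segment} for $z(x_0)$. On every sufficiently small closed ball about $x_0$ we have
\[
z(x)+t\bar z\in U\quad(|t|\le1),\qquad d(z(x))\le2d(z(x_0)).
\]
By Vitali's covering theorem, finitely many disjoint balls of this kind carry at least half of $\int d(z)^2$.

Consider one of these balls. Choose a smooth $\psi$, compactly supported in its interior, with $0\le\psi\le1$ and $\int\psi^2$ at least half its volume. Since $\bar E\cdot\bar D=0$, there is a unit vector $\nu$ with $\bar E\parallel\nu$ and $\bar D\perp\nu$. Add to $\Pi$ the field
\[
n^{-2}\,\psi(x)\,(\bar D-\bar E)\cos(n\nu\cdot x).
\]
This changes $\cE\Pi$ by $\psi\bar E\cos(n\nu\cdot x)+O(1/n)$ and $\cD\Pi$ by $\psi\bar D\cos(n\nu\cdot x)+O(1/n)$. The values $z(x)+t\bar z$ form a compact subset of $U$, so the new potential is admissible for large $n$.

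Let $\Pi^n$ be the result of doing this in all the balls. The two convergence statements are immediate. Also, $\|z[\Pi^n]-z\|^2_{L^2}$ tends to the sum over the balls of $\frac12|\bar z|^2\int\psi^2$. This sum is at least $\frac1{32}\big(\frac a{2b}\big)^2\int d(z)^2$. Take $c_0$ to be half this constant and discard finitely many $n$.
\end{proof}

\subsection{Convergence of the laminates}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By (\ref{energy}) and Proposition~\ref{prop:eff}(iii), $M=\sup|\curl\Pi_0|>0$. Using Lemma~\ref{lem:step}, choose admissible potentials $\Pi_1,\Pi_2,\dots$ so that $z_j=z[\Pi_j]$ satisfy
\begin{gather}
\sup|\curl(\Pi_{j+1}-\Pi_j)|\le2^{-j-2}M,\qquad |\langle z_{j+1}-z_j,z_i\rangle|\le2^{-j}\quad(0\le i\le j),\label{choice1}\\
\|z_{j+1}-z_j\|^2\ge c_0\int d(z_j)^2.\label{choice2}
\end{gather}
Here the norm and inner product are those of $L^2$. The fields $\curl\Pi_j$ converge uniformly to a nonzero limit. By (\ref{energy}), the norms $\|z_j\|$ are bounded.

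By (\ref{choice1}),
\[
\big|\,\|z_{j+1}\|^2-\|z_j\|^2-\|z_{j+1}-z_j\|^2\big|\le2^{1-j}.
\]
Hence $\sum\|z_{j+1}-z_j\|^2<\infty$, and $\|z_j\|^2$ converges. For $l>i$,
\[
\|z_l-z_i\|^2=\|z_l\|^2-\|z_i\|^2-2\langle z_l-z_i,z_i\rangle ,
\]
and the last term is $O(2^{-i})$ by (\ref{choice1}). So $z_j$ converges in $L^2$ to some $z=(X,Y)$ that vanishes outside $B$. By (\ref{choice2}), $d(z)=0$ almost everywhere.

Let $(E,D)$ correspond to $z$, and put $\Omega=\{x\in B:Y(x)\ne0\}$. Then $D=bE$ almost everywhere in $\Omega$, and $D=aE$ outside $\Omega$. Passing to the limit in (\ref{hertz}) gives $\curl\curl E=D$ and $\curl E=\lim\curl\Pi_j\ne0$. Thus $E$ is the required bound state.
\end{proof}

\section{Transfer to a graded isotropic medium}\label{sec:holder}

To prove Theorem~\ref{thm:holder}, we replace laminates by smooth oscillations of decreasing amplitude. An oscillation of amplitude $\delta^{1/2}$ in the permittivity produces effective anisotropy of size $\delta$.

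\subsection{The cell problem}

Let $\mathcal N$ consist of the six vectors $\mathbf e_i\pm\mathbf e_l$ with $1\le i<l\le3$, and write $\hat\nu=\nu/|\nu|$. The matrices $\hat\nu\otimes\hat\nu$, $\nu\in\mathcal N$, form a basis of the symmetric matrices, and their sum is $2I$. Hence there is $C_*$ such that, for symmetric $S$ and $c\ge C_*|S|$,
\begin{equation}\label{six}
cI-S=\sum_{\nu\in\mathcal N}\gamma_\nu\,\hat\nu\otimes\hat\nu,\qquad c/4\le\gamma_\nu\le c,
\end{equation}
with $\gamma_\nu$ linear in $(c,S)$.

Let $\tilde\eps>0$ be a number, and let $g(y)=\sum_{\nu\ne0}g_\nu e^{i\nu\cdot y}$ be a real vector-valued trigonometric polynomial with zero mean. Split $g_\nu=g_\nu^\parallel+g_\nu^\perp$ into parts parallel and orthogonal to $\nu$, and define
\[
\pi[g]=\sum_\nu|\nu|^{-2}\big(g_\nu^\perp+\tilde\eps^{-1}g_\nu^\parallel\big)e^{i\nu\cdot y},\qquad
\se[g]=-\tilde\eps^{-1}\sum_\nu g_\nu^\parallel e^{i\nu\cdot y}.
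\]
Then
\begin{equation}\label{cell}
\nabla_y\dv_y\pi[g]=\se[g],\qquad \curl_y\curl_y\pi[g]=g+\tilde\eps\,\se[g].
\end{equation}
Angle brackets will denote the mean over $y$.

\subsection{The iteration}

Let $\delta_0\le1/16$ be small, and put
\[
\delta_{j+1}=\delta_j^{5/4},\qquad \tau_j=\tfrac12\tau(1+2^{-j}),
\]
with $\tau$ from Proposition~\ref{prop:eff}. Note that $2^j\le\delta_j^{-1}$. Constants below are independent of $j$, $\delta_0$ and $R$.

We construct potentials $\Pi_j$ and scalar functions $\eps_j$, starting from $\Pi_0$ and $\eps_0=1$. On $B$, define the normalized field and error by
\[
u_j=\frac{\cE\Pi_j}w,\qquad f_j=\frac{\cD\Pi_j-\eps_j\,\cE\Pi_j}{w}.
\]
We have $u_0\in\cO(1)$ and $f_0\in\cO(h)$, and $h=R^{-1/2}k^{-1/4}$. Once $\delta_0$ is fixed, choose $R\ge R_0$ so large that
\begin{equation}\label{f0}
|f_0|\le\delta_0k^{-1/4}.
\end{equation}
Consider the increasing compact sets
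\[
V_j=\{x\in B:\ |u_0|\ge\tau_j,\ \ k\le2\delta_j^{-4}\}.
\]
The induction hypotheses are:
\begin{itemize}
\item[(a)] $\Pi_j-\Pi_0$ and $\eps_j-1$ are smooth and supported in $V_j$;
\item[(b)] $|f_j|\le\delta_j$;
\item[(c)] $|u_j-u_0|+|\eps_j-1|\le\sum_{i<j}\delta_i^{1/4}$;
\item[(d)] $|\nabla(u_j-u_0)|+|\nabla(f_j-f_0)|+|\nabla\eps_j|\le\delta_j^{-9}$.
\end{itemize}
They hold for $j=0$. We take $\delta_0$ so small that $\sum_i\delta_i^{1/4}\le\min\{\tau/8,1/2\}$.

\begin{lemma}\label{lem:nash}
If $\delta_0$ is small enough and {\rm(a)--(d)} hold for $j$, then there are $\Pi_{j+1}$ and $\eps_{j+1}$ for which they hold for $j+1$. Moreover, $u'=u_{j+1}-u_j$ and $\eps'=\eps_{j+1}-\eps_j$ satisfy
\begin{equation}\label{increments}
|u'|+|\eps'|\le C\delta_j^{1/2},\qquad |\nabla u'|+|\nabla\eps'|\le C\delta_j^{-11}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\delta=\delta_j$, and set $r=\delta^{21/2}$ and $\Lambda=\delta^{-23/2}$.

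\emph{Cutoff.} Let $\beta$ be the product of a smooth function of $|u_0|$ and a smooth function of $k$, chosen so that $0\le\beta\le1$, $\beta$ is supported in the interior of $V_{j+1}$, and
\[
\beta=1\quad\text{on }\{|u_0|\ge\tau_j,\ k\le\delta^{-5}\}.
\]
We can arrange that $|\nabla^m\beta|\le C_m(2^j\delta^{-5})^m\le C_mr^{-m}$.

A point with $\beta\ne1$ lies outside $V_j$, so $f_j=f_0$ there. At such a point either $|u_0|<\tau$, and then $f_0=0$ by Proposition~\ref{prop:eff}(ii), or $k>\delta^{-5}$, and then (\ref{f0}) applies. Hence
\begin{equation}\label{leftover}
|(1-\beta^2)f_j|\le\delta_0\,\delta^{5/4}\quad\text{on }B .
\end{equation}

\emph{Mollification.} By (S1), the $r$-neighbourhood of $V_{j+1}$ lies in $\{k\le3\delta^{-5}\}$. There $u_j,f_j,\eps_j$ have gradients at most $C\delta^{-9}$, by (d). Let $\tilde u,\tilde f,\tilde\eps$ be their mollifications at scale $r$. On $V_{j+1}$,
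\begin{gather*}
|\tilde u-u_j|+|\tilde f-f_j|+|\tilde\eps-\eps_j|\le C\delta^{3/2},\\
|\nabla^m\tilde u|+|\nabla^m\tilde\eps|+\delta^{-1}|\nabla^m\tilde f|\le C_mr^{-m}.
\end{gather*}
By (c), we also have $|\tilde u|\ge\tau/4$ and $\frac12\le\tilde\eps\le\frac32$ on $V_{j+1}$.

\emph{The oscillation.} On $V_{j+1}$, the matrix $S=S(\tilde u,\tilde f)$ from (\ref{Sdef}) satisfies $S\tilde u=\tilde f$ and $|\nabla^mS|\le C_m\delta r^{-m}$. Apply (\ref{six}) with $c$ a sufficiently large fixed multiple of $\delta$. Put
\[
A_\nu=\beta\sqrt{2\tilde\eps\gamma_\nu},\qquad q(x,y)=\sum_{\nu\in\mathcal N}A_\nu(x)\cos(\nu\cdot y).
\]
Since $\gamma_\nu\ge c/4$, we have $|\nabla^mA_\nu|\le C_m\delta^{1/2}r^{-m}$. Treating $x$ as a parameter in the cell problem, define
\[
g_1=q\tilde u,\qquad g_2=q\,\se[g_1]-\langle q\,\se[g_1]\rangle,\qquad g=g_1+g_2 .
\]
The frequencies of $g$ lie in a fixed finite set. The Fourier coefficients of $g_1$ and $g_2$ have $m$-th derivatives in $x$ bounded by $C_m\delta^{1/2}r^{-m}$ and $C_m\delta r^{-m}$, respectively. By (\ref{six}),
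\begin{equation}\label{mean}
\langle q\,\se[g_1]\rangle=-\frac1{2\tilde\eps}\sum_{\nu\in\mathcal N}A_\nu^2\,(\hat\nu\cdot\tilde u)\hat\nu=\beta^2(\tilde f-c\tilde u).
\end{equation}
Define $\Pi_{j+1}=\Pi_j+\Pi'$ and $\eps_{j+1}=\eps_j+\eps'$ by
\[
\Pi'(x)=\Lambda^{-2}w(x)\,\pi[g](x,\Lambda x),\qquad \eps'(x)=c\beta(x)^2+q(x,\Lambda x).
\]
Both are smooth and supported in $V_{j+1}$, so (a) holds for $j+1$.

\emph{The new error.} Put $u'=\cE\Pi'/w$ and $v'=\cD\Pi'/w$. On $V_{j+1}$ we have $|\nabla^mw|\le C_mr^{-m}w$. A derivative that falls on $w$ or on a Fourier coefficient, instead of on the fast variable, gains a factor $1/(r\Lambda)=\delta$. So (\ref{cell}) gives, at $y=\Lambda x$,
\[
u'=\se[g]+O(\delta^{3/2}),\qquad v'=g+\tilde\eps\,\se[g]+O(\delta^{3/2}).
\]
In the same way, $u',v',\eps'$ are bounded by $C\delta^{1/2}$, and their gradients by $C\delta^{1/2}\Lambda=C\delta^{-11}$. This proves (\ref{increments}), and (c) follows for small $\delta_0$.

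The new error is exactly
\begin{equation}\label{newf}
f_{j+1}=f_j+v'-\eps_ju'-\eps'(u_j+u').
\end{equation}
On $V_{j+1}$, insert the expansions above and use (\ref{mean}):
\begin{align*}
f_{j+1}&=f_j+g_1+g_2-(c\beta^2+q)\tilde u-q\,\se[g_1]+O(\delta^{3/2})\\
&=f_j-\beta^2\tilde f+O(\delta^{3/2})\;=\;(1-\beta^2)f_j+O(\delta^{3/2}).
\end{align*}
Outside $V_{j+1}$ we have $\beta=0$ and $f_{j+1}=f_j$. By (\ref{leftover}),
\[
|f_{j+1}|\le\delta_0\delta^{5/4}+C\delta^{3/2}\le\delta^{5/4}
\]
for small $\delta_0$. This is (b).

Finally, (\ref{newf}) gives $|\nabla(f_{j+1}-f_j)|\le C\delta^{-11}$. The left side of (d) for $j+1$ is therefore at most $\delta^{-9}+C\delta^{-11}$. For small $\delta_0$ this is at most $\delta^{-45/4}=\delta_{j+1}^{-9}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Interpolating in (\ref{increments}) gives
\[
\|\eps_{j+1}-\eps_j\|_{C^{1/25}}+\|u_{j+1}-u_j\|_{C^{1/25}}\le C\delta_j^{\frac12-\frac{23}{2}\cdot\frac1{25}}=C\delta_j^{1/25}.
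\]
So $\eps_j$ converges in $C^{1/25}$ to a scalar function $\eps$ that equals $1$ outside $B$. For small $\delta_0$ we have $\|\eps-1\|_{C^{1/25}}\le\kappa$.

Since $w$ and $\nabla w$ are bounded, $\cE\Pi_j$ converges in $C^{1/25}$ to a field $E$ supported in $\overline B$. It is nonzero by (c) and Proposition~\ref{prop:eff}(iii). By (b), $\cD\Pi_j=\eps_j\cE\Pi_j+wf_j$ converges uniformly to $\eps E$. Passing to the limit in (\ref{hertz}) gives $\curl\curl E=\eps E$.
\end{proof}

\section{Periodic crystals and finite structures}\label{sec:cons}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
Take the medium of Theorem~\ref{thm:two}, or a rescaled medium from Theorem~\ref{thm:holder}, with a bound state at frequency $\omega$ supported in $\overline{B_R}$. Repeat the body periodically on a cubic lattice of period greater than $2R$. The lattice translates of the bound state have disjoint supports, and each solves (\ref{maxwell}) in the periodic medium.
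\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:life}]
Let $\Omega$, $\eps$ and $E$ be given by Theorem~\ref{thm:two}, and put $H_0=\omega^{-1}\curl E$. The fields
\[
\mathsf E=E\sin\omega t,\qquad \mathsf H=H_0\cos\omega t
\]
solve $\eps\,\partial_t\mathsf E=\curl\mathsf H$ and $\partial_t\mathsf H=-\curl\mathsf E$, and they vanish outside $B_R$.

Choose finite unions of cubes $\Omega_n\subset B_R$ with $|\Omega_n\triangle\Omega|\to0$, and let $\eps^{(n)}$ be the corresponding permittivities. Let $(\mathsf E_n,\mathsf H_n)$ be the solution for $\eps^{(n)}$ with initial data $(0,H_0)$. The difference $(\mathsf E_n-\mathsf E,\mathsf H_n-\mathsf H)$ has zero initial data. It solves Maxwell's equations for $\eps^{(n)}$ with source $(\eps-\eps^{(n)})\partial_t\mathsf E$.

The evolution is unitary in the energy norm. By Duhamel's formula, the energy norm of the difference on $[0,T]$ is at most
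\[
\eps_1^{-1/2}(\eps_2-\eps_1)\,\omega T\,\|E\|_{L^2(\Omega_n\triangle\Omega)} .
\]
This tends to zero. Outside $B_R$ the difference equals $(\mathsf E_n,\mathsf H_n)$, and the total energy of $(\mathsf E_n,\mathsf H_n)$ does not depend on $n$. The claim follows for large $n$.
\end{proof}

\appendix
\section{Calculations}

We verify (\ref{packets}). Fix $j$, and put
\[
\psi_j=W\chi_je^{i\xi_j\cdot x},\qquad \mu=i\xi_j-\eta(x),\qquad \mu_j=i\xi_j-\eta_j .
\]
Direct differentiation gives
\[
\nabla^2\psi_j=We^{i\xi_j\cdot x}\big[(\mu\otimes\mu-\nabla\eta)\chi_j+\mu\otimes\nabla\chi_j+\nabla\chi_j\otimes\mu+\nabla^2\chi_j\big].
\]
On the support of $\chi_j$, (\ref{scales}) and (S1) show that
\[
\mu\in\cO(k),\qquad \mu-\mu_j\in\cO(hk),\qquad \nabla\chi_j\in\cO(hk),\qquad \nabla\eta\in\cO(h^2k^2),\qquad e^{i\xi_j\cdot x}\in\cO(1).
\]
Hence, uniformly in $j$,
\begin{equation}\label{hessian}
\nabla^2\psi_j-(\mu_j\otimes\mu_j)\,\psi_j\in\cO(hw).
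\end{equation}
Since $\xi_j\perp\eta_j$, we have $\mu_j\cdot\mu_j=|\eta_j|^2-|\xi_j|^2=-1$. Taking the trace in (\ref{hessian}) gives $(\Delta+1)\psi_j\in\cO(hw)$.

Next, $\mu_j\cdot p_j=-|\eta_j|$. Applying (\ref{hessian}) to $p_j$ gives
\[
\cE(p_j\psi_j)-k_j^2v_j\psi_j\in\cO(hw),\qquad v_j=k_j^{-2}\big[(1+|\eta_j|^2)p_j-i|\eta_j|\xi_j\big].
\]
By (\ref{scales}), the real part of $v_j$ has length between $1$ and $4$, and the imaginary part has length at most $4$. So $1\le|v_j|\le8$.

Finally, $k_j^2W/w=1+O(h)$ on the support of $\chi_j$, and at most $N$ of these supports contain any given point. Taking real parts and summing over $j$ gives (\ref{packets}).

\end{document}
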